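\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz-cd}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{property}[thm]{Property}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
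\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\an}{\mathrm{an}}

\begin{document}
\title{\textbf{Equisingular slices and an Ehresmann theorem for moduli stacks}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a relative \'etale slice theorem at points with linearly reductive stabilizers which requires no smoothness of the source, the target, the morphism or the stabilizers. In any characteristic, a family of stacks is \'etale locally constant at such a point as soon as one smooth atlas is. Over the complex numbers, we show that a family with proper good moduli space satisfies this condition if and only if it is a real analytic fiber bundle of stacks. In particular, Ehresmann's theorem holds for smooth families with proper good moduli space, over any base. This strengthens theorems of de Cataldo, Fernandez Herrero and Ib\'a\~nez N\'u\~nez. As an application, the Dolbeault and Betti stacks of a smooth projective variety are real analytically isomorphic, for every connected reductive structure group.
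\end{abstract}

\tableofcontents

\section{Introduction}

Ehresmann's theorem says that a smooth proper family of complex varieties is a fiber bundle. Every topological invariant of the fibers is therefore constant over a connected base.

A moduli problem that depends on parameters usually gives a family of algebraic stacks $\cX\to S$. Such a family is rarely separated, and the role of properness is played by a good moduli space $M$ which is proper over $S$. De Cataldo, Fernandez Herrero and Ib\'a\~nez N\'u\~nez studied the case where $S$ and $\cX\to S$ are smooth. Building on the work of Alper--Hall--Rydh \cite{AHR20,AHR}, they proved a relative \'etale slice theorem \cite[Thm.~2.1]{dCFI}. They deduced that $M\to S$ is \'etale locally a product, that the cohomology and intersection cohomology of its fibers are locally constant, and, for projective families over $\bC$, that it is a topological fiber bundle. Kinjo \cite{Kin} later showed that the stacks $\cX_s$ have isomorphic rational cohomology rings. These results leave open whether the stacks $\cX_s$ are homeomorphic, and they do not cover singular stacks such as those of Higgs bundles.

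In this paper we prove Ehresmann's theorem for the stack itself, and we determine exactly when it holds. Call a morphism of stacks \emph{equisingular} if it is a product locally for the smooth topology (Definition \ref{def:equi}). Smooth morphisms are equisingular. The condition only concerns the singularities of an atlas. It makes no reference to the stabilizers, or to the way in which points of the atlas are identified.

We first prove a slice theorem for equisingular morphisms of stacks (Theorem \ref{thm:slice}). It replaces the smoothness of the morphism in \cite[Thm.~2.1]{dCFI} by equisingularity and drops the other smoothness hypotheses. When the target is an algebraic space, it gives the following.

\begin{thm}[Corollary \ref{cor:moduli}]\label{thm:A}
Let $k$ be an algebraically closed field of any characteristic, and let $S$ be an algebraic space of finite type over $k$. Let $\cX\to S$ be a stack of finite type with affine relative diagonal and good moduli space $M$. Then $\cX\to S$ is equisingular if and only if every point $m\in M(k)$, with image $s\in S(k)$, has an \'etale neighborhood $U\to M$ with an \'etale $S$-morphism $U\to M_s\times S$ and a $U$-isomorphism
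\[
\cX\times_M U\;\cong\;\cX_s\times_{M_s}U .
\]
\end{thm}

Consequently, the results of \cite{dCFI} on $\ell$-adic cohomology, intersection cohomology and Hodge structures hold for all equisingular families (Remark \ref{rem:coh}).

Over the complex numbers, the product decomposition can be made global along the fiber. We write $\cX_\bR$ for the real analytic stack underlying $\cX$.

\begin{thm}[Theorem \ref{thm:ehresmann}]\label{thm:B}
Let $S$ be any scheme of finite type over $\bC$. Let $\cX\to S$ be a stack of finite type with affine relative diagonal, and suppose that it has a good moduli space $M$ which is proper over $S$. The following are equivalent.
\begin{enumerate}[(a)]
\item The morphism $\cX\to S$ is equisingular.
\item Every $s\in S(\bC)$ has an open neighborhood $D\subset S_\bR$ over which there is an isomorphism of real analytic stacks $\cX_\bR|_D\cong(\cX_s)_\bR\times D$.
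\end{enumerate}
In particular, (b) holds if $\cX\to S$ is smooth. The isomorphism can be chosen to cover a real analytic trivialization of $M$, and to be complex algebraic on every fiber of $\cX\to M$.
\end{thm}

Already for smooth families this is stronger than \cite[Thm.~1.3(a)]{dCFI}. It trivializes the stack as well as its moduli space, the trivialization is real analytic, the base may be singular, and $M$ need not be projective. For a quotient stack $X/G$ we obtain a trivialization of $X$ that is equivariant for the whole complex group $G$.

Section \ref{sec:app} contains applications. The stacks of semistable $G$-bundles of given degree on two curves of the same genus are real analytically isomorphic, and there is a similar statement for sheaves on surfaces. Our main application concerns singular stacks.

\begin{thm}[Theorem \ref{thm:naht}]\label{thm:C}
Let $Y$ be a smooth connected projective complex variety and let $G$ be a connected reductive group. Let $R_\Dol$ be the scheme of semistable $G$-Higgs bundles on $Y$ with vanishing rational Chern classes, framed at a point. There is a $G$-equivariant real analytic isomorphism
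\[
R_\Dol\;\cong\;\Hom(\pi_1(Y),G).
\]
In particular, the Dolbeault and Betti moduli stacks of $Y$ are homeomorphic.
\end{thm}

Nonabelian Hodge theory gives a homeomorphism between the two good moduli spaces. It also gives a bijection between the two schemes above, but Simpson showed that this bijection is not continuous in general \cite[\S7]{Sim94}. For $G=\mathrm{GL}_n$ and $Y$ a curve, Davison, Hennecart and Schlegel Mejia \cite{DHS} proved that the two stacks nevertheless have the same rational Borel--Moore homology. Theorem \ref{thm:C} implies this for all $G$, all $Y$ and all coefficients. Our isomorphism depends on choices, and we do not claim that it covers the nonabelian Hodge homeomorphism.

The proof of Theorem \ref{thm:B} rests on a second slice theorem, which holds along a whole affine fiber (Theorem \ref{thm:fiber}). For smooth morphisms it is close to \cite[Prop.~7.18]{AHR}. We apply it to the ring of real analytic functions near $M_s$, which makes a proper fiber behave like an affine one. The vanishing of coherent cohomology on real analytic spaces was used in a similar way by Amerik and Verbitsky \cite[\S5]{AV}, for locally trivial families of varieties. Throughout, we pass from formal to \'etale isomorphisms by the method of Alper--Hall--Rydh. The input from Hodge theory in Theorem \ref{thm:C} is due to Simpson \cite{Sim92,Sim97}.

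\subsection*{Notation}
The ground field $k$ is algebraically closed. Algebraic stacks are quasi-separated with affine stabilizers. Schemes and stacks are of finite type over $k$, unless they are only said to be Noetherian or are obtained by base change to a Noetherian ring. We denote quotient stacks by $X/G$. If $x$ is a closed point of $\cX$, then $G_x$ is its stabilizer and $\cX^{[n]}$ is the $n$-th thickening of $BG_x$ in $\cX$.

\section{Equisingular slices}

\subsection{Preliminaries and notation}\label{sec:prelim}

\begin{defn}\label{def:equi}
A morphism $f\colon\cX\to\cY$ is \emph{equisingular at} $x\in\cX(k)$ if there are schemes $T,F,V$, a smooth morphism $T\to\cY$, and smooth $T$-morphisms
\begin{equation}\label{eq:roof}
F\times T\longleftarrow V\longrightarrow\cX\times_\cY T
\end{equation}
such that $x$ is in the image of $V$. It is \emph{equisingular} if this holds for all $x$.
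\end{defn}

We may always take $T,F,V$ to be affine, and if $f$ is smooth we may take $F=\Spec k$. The equisingular locus is open, and $f$ is flat on it. Equisingularity is preserved by base change and by composition with a smooth morphism to $\cX$. By Artin approximation \cite[Cor.~2.6]{Art}, a morphism of schemes $X\to S$ is equisingular at a point $x$ over $s$ if
\begin{equation}\label{eq:formal}
\widehat\cO_{X,x}\cong\widehat\cO_{X_s,x}\mathbin{\widehat\otimes}\widehat\cO_{S,s}
\quad\text{as $\widehat\cO_{S,s}$-algebras.}
\end{equation}

Suppose given a closed substack $\cY_0\subset\cY$ and a retraction $\rho\colon\cY\to\cY_0$. For a stack $\cW$ over $\cY$, let $\cW_n$ be the preimage of the $n$-th thickening of $\cY_0$. The \emph{constant family} associated with $f\colon\cX\to\cY$ is
\[
\cX':=\cX_0\times_{\cY_0,\rho}\cY\longrightarrow\cY .
\]
It satisfies $\cX'_0=\cX_0$. Given $\cW\to\cX$, an \emph{$n$-trivialization on $\cW$} is a $\cY$-morphism $\cW_n\to\cX'$ extending $\cW_0\to\cX_0$.

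A morphism of stacks with good moduli spaces is \emph{strongly \'etale} if it is the base change of an \'etale morphism between those spaces. We use Luna's fundamental lemma in the following form (\cite[Prop.~3.2]{AHR20}, \cite[Thm.~3.14]{AHR}). Let $g$ be a finite type morphism of Noetherian stacks with affine diagonal and good moduli spaces, that of the source being affine. Suppose that $g$ is \'etale at a closed point $w$, that $g(w)$ is closed, and that $g$ induces an isomorphism of stabilizers at $w$. Then $g$ is strongly \'etale on a saturated open neighborhood of $w$.

\subsection{Slices at a point}

Let $f\colon\cX\to\cY$ be a morphism, and let $x\in\cX(k)$ and $y=f(x)$ be closed points with linearly reductive stabilizers. By \cite[Thm.~1.1]{AHR20}, there is an \'etale morphism $b\colon\cV=\Spec(C)/G_y\to\cY$ such that $b^{-1}(BG_y)$ is the residual gerbe of a fixed point and maps isomorphically to $BG_y$. Fix any such $b$, and set $\cX_y=\cX\times_\cY BG_y$.

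\begin{thm}\label{thm:slice}
If $f$ is equisingular at $x$, then there is a commutative diagram
\[
\begin{tikzcd}
(\cX_y\times_{BG_y}\cV,\,x)\ar[dr] & (\cU,u)\ar[l,"a_2"']\ar[r,"a_1"]\ar[d] & (\cX,x)\ar[d,"f"]\\
& \cV\ar[r,"b"] & \cY
\end{tikzcd}
\]
in which $a_1$ and $a_2$ are \'etale and induce isomorphisms of stabilizers at $u$. If $\cX$ has affine diagonal and a good moduli space, then $a_1$ and $a_2$ can be chosen strongly \'etale.
\end{thm}

The proof needs three lemmas. The first two produce a formal isomorphism with the constant family, in characteristic zero and in positive characteristic respectively. The third approximates it.

\begin{lemma}\label{lem:lift}
Let $f\colon\cX\to\cY$ be equisingular, let $\rho\colon\cY\to\cY_0$ be a retraction, and let $n\geq0$.
\begin{enumerate}[(a)]
\item Every point of $\cX_0$ has a smooth neighborhood $V\to\cX$ that carries an $n$-trivialization.
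\item Assume that $\operatorname{char}k=0$ or that $f$ is smooth. Let $\cW\to\cX$ be flat, with $\cW$ Noetherian, cohomologically affine and with affine diagonal. Then every $n$-trivialization on $\cW$ extends to an $(n+1)$-trivialization.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a diagram \eqref{eq:roof} with $T,F,V$ affine. Since $T_0\to\cY_0$ is smooth, $\rho$ lifts to a retraction $T_{n+1}\to T_0$. For a Noetherian affine scheme $W$ over $V$, we use this retraction to regard $W_{n+1}$ as a $T_0$-scheme. For $j\leq n+1$, a $j$-trivialization on $W$ is then the same as a $T_0$-morphism $W_j\to\cX\times_\cY T_0$ extending the given one on $W_0$. We have smooth morphisms
\begin{equation}\label{eq:roof0}
F\times T_0\longleftarrow V_0\longrightarrow\cX\times_\cY T_0 .
\end{equation}
For $W=V$, the morphism $V_n\to F\times T_0$ lifts through the left arrow to a retraction $V_n\to V_0$. Composing with the right arrow proves (a).

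We turn to (b). Let $\cJ$ be the ideal of $\cW_0$ and let $g\colon\cW_0\to\cX_0$ be the given morphism. The obstruction to extending an $n$-trivialization lies in
\[
\Ext^1\bigl(Lg^*\mathbb L_{\cX_0/\cY_0},\,\cJ^{n+1}/\cJ^{n+2}\bigr)
\]
and is compatible with smooth pullback \cite[Thm.~8.5]{Pri}. Quasi-coherent sheaves on $\cW_0$ have no higher cohomology, so this group is the group of global sections of the corresponding $\mathcal Ext^1$ sheaf. The vanishing of the obstruction can thus be checked smooth locally on $\cW$. We may therefore replace $\cW$ by a Noetherian affine scheme $W=\Spec B$ that is flat over $V$.

Lift the $n$-trivialization through the right arrow of \eqref{eq:roof0} to a morphism $W_n\to V_0$ extending $W_0\to V_0$. As the left arrow is smooth, it is enough to extend the composite $W_n\to F$ to $W_{n+1}$. If $f$ is smooth, we take $F=\Spec k$ and are done.

Suppose that $\operatorname{char}k=0$. Write $F=\Spec R$ and let $J\subset B$ be the ideal of $W_0$. We have to lift a homomorphism $\psi\colon R\to B/J^{n+1}$ which agrees modulo $J$ with the homomorphism $\phi\colon R\to B$ given by $W\to V\to F$. Choose generators $\partial_1,\dots,\partial_m$ of the $R$-module $\Der_k(R)$. For $c\in J^{\oplus m}$, the formula
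\[
\phi_c(a)=\sum_{\alpha\in\mathbb N^m}\frac{c^\alpha}{\alpha!}\,\phi\bigl(\partial_1^{\alpha_1}\cdots\partial_m^{\alpha_m}a\bigr)
\]
defines a homomorphism from $R$ to the $J$-adic completion of $B$. It suffices to find $c$ such that $\psi\equiv\phi_c$ modulo $J^{n+1}$.

Modulo $J$, we can take $c=0$. Suppose that $\psi\equiv\phi_c$ modulo $J^j$, where $1\leq j\leq n$. Then $\psi-\phi_c$ is a derivation $R\to J^j/J^{j+1}$. The $R$-module $J^j/J^{j+1}$ is flat, because $W$ is flat over $F\times T$ and $J$ comes from $T$. Hence
\[
\Der_k(R,J^j/J^{j+1})=\Der_k(R)\otimes_R J^j/J^{j+1},
\]
and our derivation is $\sum_i c'_i\,\phi\circ\partial_i$ for some $c'_i\in J^j$. It follows that $\psi\equiv\phi_{c+c'}$ modulo $J^{j+1}$, and we conclude by induction.
\end{proof}

In positive characteristic, derivations of a singular ring need not integrate, and the last argument breaks down. We replace it by a fixed point theorem.

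\begin{lemma}\label{lem:charp}
Assume that $\operatorname{char}k=p>0$. Let $\cX=\Spec(B)/G_x$ and $\cY=\Spec(C)/G_y$, where $x,y$ are fixed points and $G_x,G_y$ are linearly reductive. Let $\rho\colon\cY\to\cY_0=BG_y$ be the projection. If $f\colon(\cX,x)\to(\cY,y)$ is equisingular, then there is a compatible system of $\cY$-isomorphisms $\cX^{[n]}\to\cX'^{[n]}$.
\end{lemma}

\begin{proof}
\emph{Step 1: smooth charts.} By Nagata's theorem, $G_x^\circ$ is diagonalizable and $\pi_0(G_x)$ has order prime to $p$. In a faithful representation, $G_x$ normalizes the torus of automorphisms that act by a scalar on each weight space of $G_x^\circ$. The product $\Gamma_x$ of $G_x$ with this torus is a smooth group, which is an extension of a finite group of order prime to $p$ by the torus. Define $\Gamma_y\supset G_y$ in the same way, and set $\Gamma=\Gamma_x\times\Gamma_y$.

Let $Y\to\cY$ be the induced $\Gamma_y$-torsor. Let $X\to\cX$ be the product of the induced $\Gamma_x$-torsor with the pullback of $Y$. Then $X\to Y$ is an equivariant and equisingular morphism of affine schemes, and $\rho$ comes from an equivariant retraction $Y\to Y_0$. We have $\cX=X/\Gamma$ and $\cX'=X'/\Gamma$, where $X'=X_0\times_{Y_0}Y$.

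Let $O\subset X_0$ be the orbit corresponding to $x$, with thickenings $X^{[n]}$ and $X'^{[n]}$. Let $\Theta_n$ be the set of $\Gamma$-equivariant $Y$-isomorphisms $X^{[n]}\to X'^{[n]}$ that are the identity over $Y_0$. We must show that $\varprojlim\Theta_n$ is nonempty.

\emph{Step 2: reduction to Artinian schemes.} Fix $n$ and a power $q>n$ of $p$. The relative $q$-Frobenius morphisms of $X^{[n]}$ and $X'^{[n]}$ factor through finite equivariant morphisms to $O^{(q)}$. Every isomorphism that is the identity on $O$ commutes with these morphisms. As $\Gamma$ is smooth, we have $O^{(q)}=\Gamma/\Delta$ for a subgroup scheme $\Delta$. Again $\Delta^\circ$ is diagonalizable and $\pi_0(\Delta)$ has order prime to $p$. Let $Z$ and $Z'$ be the fibers over the base point of $\Gamma/\Delta$, so that
\[
X^{[n]}=\Gamma\times^\Delta Z,\qquad X'^{[n]}=\Gamma\times^\Delta Z'.
\]
Let $I$ be the affine scheme of $Y$-isomorphisms $Z\to Z'$ that are the identity over $Y_0$. Let $H$ be the analogous group scheme of automorphisms of $Z$. The group $\Delta$ acts on both by conjugation, and $\Theta_n=I^\Delta(k)$. The group $H$ is unipotent, since it acts trivially on the graded pieces of the filtration of $\cO_Z$ by the powers of the ideal of $Y_0$.

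\emph{Step 3: an invariant smooth torsor.} Apply Lemma \ref{lem:lift}(a) to $X\to Y$. Smooth morphisms have sections \'etale locally, so we obtain an \'etale morphism $E\to X$, with $E$ affine and with image meeting $O$, and an $n$-trivialization $E_n\to X'_n$. The latter is \'etale, because it is so over $Y_0$ and $E_n$ is flat over $Y_n$. Put $P=(E\times_XO)^{(q)}$. The Frobenius square of an \'etale morphism is Cartesian, so we get an isomorphism
\[
X^{[n]}\times_{O^{(q)}}P\;\cong\;X'^{[n]}\times_{O^{(q)}}P
\]
over $P\times Y$, which is the identity over $Y_0$.

Pull it back to $\widetilde P=\Gamma\times_{O^{(q)}}P$. The two sides become $Z\times\widetilde P$ and $Z'\times\widetilde P$, and the isomorphism becomes a $\Delta$-equivariant morphism $\alpha\colon\widetilde P\to I$. The scheme $\widetilde P$ is nonempty, and it is smooth because it is \'etale over $\Gamma$. Let $I'\subset I$ be the smallest closed subscheme through which all the morphisms
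\[
\widetilde P^{\,2j+1}\to I,\qquad (z_0,\dots,z_{2j})\mapsto\alpha(z_0)\alpha(z_1)^{-1}\alpha(z_2)\cdots\alpha(z_{2j})
\]
factor. These are equivariant morphisms from reduced schemes, so $I'$ is reduced and $\Delta$-stable. It is closed under $(a,b,c)\mapsto ab^{-1}c$. Hence it is a torsor under a smooth subgroup $H'\subset H$. This subgroup is also $\Delta$-stable, being the schematic image of $I'\times I'$ under $(a,b)\mapsto a^{-1}b$.

\emph{Step 4: a fixed point.} A point of $I'(k)$ determines a cocycle $\Delta^\circ\to H'$, that is, a homomorphic section of $H'\rtimes\Delta^\circ\to\Delta^\circ$. Over an algebraically closed field, any two sections of an extension of a group of multiplicative type by a \emph{smooth} unipotent group are conjugate by a rational point of the latter \cite[Exp.~XVII, Thm.~5.1.1(ii)]{SGA3}. So our cocycle is a coboundary, and $(I')^{\Delta^\circ}(k)$ is nonempty.

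This set is a torsor under $(H')^{\Delta^\circ}(k)$, a nilpotent group of $p$-power exponent. As $\pi_0(\Delta)$ has order prime to $p$, its first cohomology set with values in this group is trivial. It therefore has a fixed point in the torsor, and $\Theta_n\neq\emptyset$.

Finally, $\Theta_n$ is a torsor under the $k$-points of the algebraic group $H^\Delta$. This group parametrizes the equivariant $Y$-automorphisms of $X^{[n]}$ that are trivial over $Y_0$, so it does not depend on $q$, and restriction to smaller $n$ is a homomorphism of algebraic groups. Descending chains of closed subgroups stabilize. Hence $(\Theta_n)$ satisfies the Mittag-Leffler condition and has nonempty limit.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $A$ be an excellent $k$-algebra, and let $\cW\to\Spec A$ be a good moduli space of finite type with affine diagonal. Let $\cZ\subset\cW$ be either the residual gerbe of a closed point or the preimage of a closed subscheme of $\Spec A$. Denote its thickenings by $\cZ^{[n]}$. Let $\cW\to\cY\leftarrow\cX'$ be morphisms, where $\cY$ and $\cX'$ have affine diagonal, and let $r_n\colon\cZ^{[n]}\to\cX'$ be compatible $\cY$-morphisms.

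Then there are an \'etale $A$-algebra $A'$, such that $\cW_{A'}\to\cW$ is an isomorphism over $\cZ$, and a $\cY$-morphism $\cW_{A'}\to\cX'$ that extends $r_1$.
\end{lemma}

\begin{proof}
Let $I\subset A$ be the ideal of the image of $\cZ$, let $\widehat A$ be the $I$-adic completion, and set $\widehat\cW=\cW_{\widehat A}$.

\smallskip
\noindent\textbf{Claim.} \emph{Completion along $\cZ$ is an equivalence from coherent sheaves on $\widehat\cW$ to coherent formal sheaves.}
\smallskip

For a residual gerbe this is \cite[Thm.~1.6]{AHR}. In the second case it is \cite[Cor.~1.7]{AHR} when $I$ is maximal, and we reduce to that situation.

Let $E$ be a coherent sheaf on $\widehat\cW$ and let $\mathfrak F$ be a coherent formal sheaf. Then $N=\Hom(\widehat E,\mathfrak F)$ is the module of sections of the coherent formal sheaf $\mathcal Hom(\widehat E,\mathfrak F)$. Pushforward to the good moduli space is exact, preserves coherence and commutes with base change \cite[\S4]{Alp}. It follows that $N$ is a finite $\widehat A$-module, and that its completion at a maximal ideal $\fm$ is the module of homomorphisms between the $\fm$-adic completions of $E$ and $\mathfrak F$. It also follows that $N=\Hom(E,F)$ if $\mathfrak F=\widehat F$. So the exact functor of completion is fully faithful.

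By \cite[Cor.~1.7]{AHR}, the $\fm$-adic completion of $\mathfrak F$ comes from a coherent sheaf on the base change of $\widehat\cW$ to the complete local ring at $\fm$. This base change is affine over $\widehat\cW$, so that sheaf is a quotient of the pullback of some coherent sheaf $E$. Choose an element of $N$ that agrees with the surjection modulo $\fm$. It is surjective over $\fm$, and hence over a neighborhood of $\fm$ in $\Spec A/I$, because good moduli space morphisms are closed. A finite sum of such maps is a surjection from a completed coherent sheaf onto $\mathfrak F$. Apply the same argument to its kernel. This exhibits $\mathfrak F$ as the cokernel of a map of completed coherent sheaves, and the Claim follows.

\smallskip
By the Claim and Tannaka duality (\cite{HR}; see \cite[\S1.7]{AHR}), the $r_n$ come from a $\cY$-morphism $\widehat\cW\to\cX'$. The functor sending an $A$-algebra $B$ to the set of isomorphism classes of $\cY$-morphisms $\cW_B\to\cX'$ commutes with filtered colimits. Since $A\to\widehat A$ is regular, Popescu's theorem \cite{Pop} shows that our morphism is defined over a smooth $A$-algebra $B$ mapping to $\widehat A$. By smoothness, $B\to A/I^2$ lifts to a homomorphism $B\to A'$, where $A'$ is \'etale over $A$ and $A'/I^2A'=A/I^2$. Base change to $A'$ gives the required morphism.
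\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slice}]
Replace $\cY$ by $\cV$, with its retraction onto $\cY_0=BG_y$. By \cite[Thm.~1.1]{AHR20}, we may replace $\cX$ by an \'etale neighborhood $\Spec(B)/G_x$ of $x$. Indeed, the constant family of such a neighborhood is an \'etale neighborhood of $x$ in $\cX_y\times_{BG_y}\cV$. After passing to a saturated open substack of the same form, we may assume that $f$ is equisingular.

There are compatible $\cY$-isomorphisms $r_n\colon\cX^{[n]}\to\cX'^{[n]}$. In positive characteristic this is Lemma \ref{lem:charp}. In characteristic zero, Lemma \ref{lem:lift}(b) with $\cW=\cX$ gives compatible $\cY$-morphisms $\cX_n\to\cX'_n$ that extend the identity of $\cX_0$. They are isomorphisms because $\cX_n$ is flat over $\cY_n$, and we restrict them to $\cX^{[n]}$.

Lemma \ref{lem:approx} now provides a strongly \'etale morphism $a_1\colon(\cU,u)\to(\cX,x)$ and a $\cY$-morphism $a_2\colon\cU\to\cX'$ extending $r_1$. The induced morphisms $\cU^{[n]}\to\cX'^{[n]}$ are closed immersions, since this holds for $n=1$ \cite[Prop.~A.8]{AHR20}. Their source and target are isomorphic via $r_n$, and a closed immersion of a Noetherian stack into itself is an isomorphism. So $a_2$ is \'etale at $u$, and after shrinking $\cU$ it is \'etale. The last assertion follows from Luna's fundamental lemma, applied to the morphisms from $\cU$ to the original stacks.
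\end{proof}

\begin{remark}
Suppose that $f$, $\cY$ and $G_y$ are smooth. Let $N_y$ be the normal space to $BG_y$ in $\cY$, and let $N_{f,x}$ be the normal space to $BG_x$ in $\cX_y$. By \cite[Thm.~1.2]{AHR20}, $\cV$ and $\cX_y$ are \'etale locally $N_y/G_y$ and $N_{f,x}/G_x$. Since $G_y$ is smooth, these identifications can be made over $BG_y$. The constant family becomes $(N_{f,x}\oplus N_y)/G_x\to N_y/G_y$, and we recover \cite[Thm.~2.1]{dCFI}.
\end{remark}

\begin{example}
Let $\operatorname{char}k=p$ and $S=\Spec k[t]$. Each of the following families has nontrivial stabilizers only over $t=0$, and so is not \'etale locally constant.
\begin{enumerate}[(a)]
\item The quotient of $\bA^1_S$ by $\mathbb Z/p$, acting by $z\mapsto z+t$. It is smooth over $S$, so linear reductivity cannot be dropped.
\item The quotient of $\{z^p=t^p\}\subset\bA^1_S$ by $\mu_p$, acting by scaling $z$. Its flat chart $\{z^p=t^p\}\cong\alpha_p\times S$ is a product, so smooth charts cannot be replaced by flat ones in Definition \ref{def:equi}.
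\end{enumerate}
\end{example}

\begin{coroll}\label{cor:moduli}
Let $\cX\to S$ be a stack with affine relative diagonal over an algebraic space, with good moduli space $M$. Then $\cX\to S$ is equisingular if and only if for every $m\in M(k)$, with image $s$, there are \'etale $S$-morphisms $M_s\times S\leftarrow U\to M$, with $m$ in the image of $U$, and a $U$-isomorphism $\cX\times_MU\cong\cX_s\times_{M_s}U$.
\end{coroll}

\begin{proof}
We may assume that $S$ is affine. If $\cX\to S$ is equisingular, apply Theorem \ref{thm:slice} with $\cV=\cY=S$ at the closed point over $m$, and let $U$ be the good moduli space of $\cU$. For the converse, take $T=S$ and let $F$ be an atlas of $\cX_s$ in \eqref{eq:roof}.
\end{proof}

\begin{remark}\label{rem:coh}
Thus the good moduli space $\bar f\colon M\to S$ of an equisingular family is locally isotrivial in the sense of \cite[Def.~3.1]{dCFI}. Suppose that $\bar f$ is a proper morphism of schemes and that $S$ is smooth and connected. By \cite[Thm.~3.4]{dCFI}, the sheaves $R^i\bar f_*\overline{\mathbb Q}_\ell$ and $R^i\bar f_*\mathcal{IC}_M$ are lisse, and $R\bar f_*\mathcal{IC}_M$ is the sum of its shifted cohomology sheaves. If $k=\bC$ and $\bar f$ is projective, the corresponding rational local systems underlie variations of mixed and of pure Hodge structures respectively \cite[Prop.~3.12]{dCFI}.
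\end{remark}

\subsection{Slices along a fiber}

The next theorem gives a product decomposition around an entire affine fiber. The auxiliary stack $\cT$ records additional structure to be preserved, such as a principal bundle or a divisor.

\begin{thm}\label{thm:fiber}
Let $S$ be an affine scheme and let $s\in S(k)$. Let $f\colon\cX\to S\times\cT$ be an equisingular morphism of stacks with affine diagonal, and suppose that $\cX$ has a good moduli space $M$. Assume that $\operatorname{char}k=0$ or that $f$ is smooth. Let $A$ be an excellent $k$-algebra with a flat morphism $\Spec A\to M$.

After replacing $A$ by an \'etale $A$-algebra with the same fiber over $s$, there are a morphism $h\colon\Spec A\to M_s$, equal to the given morphism over $s$, and an isomorphism
\[
\cX\times_M\Spec A\;\cong\;\cX_s\times_{M_s,h}\Spec A
\]
over $\Spec A\times\cT$, equal to the identity over $s$.
\end{thm}

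\begin{proof}
Take $\cY=S\times\cT$, with its projection onto $\cY_0=\{s\}\times\cT$. The constant family is $\cX_s\times S$. The stack $\cW=\cX\times_M\Spec A$ is flat over $\cX$ and has good moduli space $\Spec A$. By Lemma \ref{lem:lift}(b), it carries compatible $n$-trivializations for all $n$. By Lemma \ref{lem:approx}, after replacing $A$ there is a $\cT$-morphism $\cW\to\cX_s$ that extends the projection $\cW_s\to\cX_s$. It induces a morphism $h\colon\Spec A\to M_s$ of good moduli spaces, and hence a morphism
\[
g\colon\cW\longrightarrow\cX_s\times_{M_s,h}\Spec A
\]
over $\Spec A\times\cT$ which is the identity over $s$.

As $\cW$ is flat over $S$, the fiberwise criterion for flatness shows that $g$ is \'etale along $\cW_s$. By Luna's fundamental lemma, $g$ is strongly \'etale over an open neighborhood of the fiber $(\Spec A)_s$, and we may take this neighborhood to be affine. Since $g$ induces the identity on good moduli spaces, it is an isomorphism there.
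\end{proof}

\section{Topology in families}

From now on $k=\bC$.

\subsection{Preliminaries on real analytic stacks}\label{sec:real}

Real analytic spaces are the ringed spaces that are locally defined by finitely many real analytic equations. They may be nonreduced. A complex space $Z$, with conjugate $\overline Z$, has an underlying real analytic space $Z_\bR$. Its sheaf of complex valued functions is the restriction of $\cO_{Z\times\overline Z}$ to the diagonal. The diagonal is a real analytic section $\delta$ of the projection $Z\times\overline Z\to Z$.

The functor $Z\mapsto Z_\bR$ preserves fiber products and flatness, and takes smooth morphisms to submersions. Applied to a smooth groupoid presenting an algebraic stack $\cX$, it defines a stack $\cX_\bR$ on real analytic spaces. This stack is independent of the presentation, and its formation commutes with fiber products. An isomorphism of such stacks induces an isomorphism of the underlying topological stacks.

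We use the following facts. The diagonal of $Z\times\overline Z$ has a basis of Stein neighborhoods \cite[Ch.~III]{GMT}. If $K$ is a compact semianalytic subset of a complex space and has a basis of Stein neighborhoods, then the ring $\cO(K)$ of germs of holomorphic functions along $K$ is Noetherian \cite[Thm.~I.9]{Fri} and excellent \cite[\S1]{Bin}. By Cartan's theorems, its maximal ideals correspond to the points of $K$, and its completed local rings are those of the complex space. Moreover, taking sections over $K$ is an exact tensor functor from coherent sheaves to finite $\cO(K)$-modules.

\subsection{Real analytic local triviality}

\begin{thm}[Ehresmann theorem for stacks]\label{thm:ehresmann}
Let $\cX\to S$ be a stack with affine relative diagonal over a scheme. Suppose that it has a good moduli space $\pi\colon\cX\to M$ with $M$ proper over $S$. Then $\cX\to S$ is equisingular if and only if every $s\in S(\bC)$ has an open neighborhood $D\subset S_\bR$ with a $D$-isomorphism
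\[
\Psi\colon\cX_\bR|_D\xrightarrow{\ \sim\ }(\cX_s)_\bR\times D .
\]
In that case $\Psi$ can be chosen with the following properties.
\begin{enumerate}[(a)]
\item It is the identity over $s$, it covers an isomorphism $M_\bR|_D\cong(M_s)_\bR\times D$, and on each fiber of $\pi$ it is an isomorphism of complex algebraic stacks.
\item It commutes with a given morphism $\cX\to\cT$, provided that $\cT$ has affine diagonal and $\cX\to S\times\cT$ is equisingular. In particular, if $\cX=X/G$ for an affine algebraic group $G$, it comes from a $G$-equivariant isomorphism $X_\bR|_D\cong(X_s)_\bR\times D$.
\item If $M$ is projective over $S$, the trivializations of $M$ and $X$ are semialgebraic.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $S$ is affine. Suppose first that $\cX\to S\times\cT$ is equisingular, where $\cT$ may be a point. Then $\cX$ is flat over $S$, and hence so is $M$ \cite[Thm.~4.16]{Alp}.

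\smallskip
\noindent\textbf{Claim.} \emph{There is a morphism $B\to M$ from an affine scheme of finite type, together with}
\begin{enumerate}[(i)]
\item \emph{a morphism $h\colon B\to M_s$ and an isomorphism $\cX\times_MB\cong\cX_s\times_{M_s,h}B$ over $B\times\cT$, which over $s$ are the given morphism and the identity;}
\item \emph{a real analytic section $\sigma$ of $B_\bR\to M_\bR$ over an open neighborhood $M^\circ$ of $M_s$.}
\end{enumerate}

\noindent\emph{Proof of the Claim.} Let $Z=M^\an\times\overline{M^\an}$, with first projection $p$. The set $K=\delta(M_s)$ is a compact real analytic subset of $Z$. Intersect the Stein neighborhoods of the diagonal with the preimages of small Stein neighborhoods of $(s,s)$ in $S^\an\times\overline{S^\an}$. Since $M\to S$ is proper, this gives a basis of Stein neighborhoods of $K$. So the facts in Subsection \ref{sec:real} apply to $A=\cO(K)$.

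By Tannaka duality \cite[Thm.~1.1]{HR}, the tensor functor $E\mapsto\Gamma(K,p^*E^\an)$ on coherent sheaves is the pullback along a morphism $\Spec A\to M$. By the uniqueness in the same theorem, this morphism agrees with $p$ on every infinitesimal neighborhood of every point of $K$. In particular it is flat.

Apply Theorem \ref{thm:fiber} to $A$. The morphism to $M$, the \'etale algebra, the morphism $h$ and the isomorphism of stacks all descend to a finitely generated subalgebra $A_1\subset A$. We obtain $B_1=\Spec A_1\to M$ and an \'etale morphism $B\to B_1$, which is an isomorphism over $s$, such that $B$ satisfies (i).

The inclusion $A_1\subset A$ defines a holomorphic map from a neighborhood of $K$ to $B_1^\an$. After shrinking the neighborhood this map lifts $p$, because it does so formally at each point of $K$. Its composite with $\delta$ is a real analytic section of $B_1\to M$ near $M_s$. Since $B\to B_1$ is \'etale and is an isomorphism over $s$, this section lifts to $B$ on a neighborhood of the compact set $M_s$. This proves the Claim.

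\smallskip
Pulling back the isomorphism in (i) along $\sigma$, we get an isomorphism
\begin{equation}\label{eq:pull}
\cX_\bR|_{M^\circ}\;\cong\;(\cX_s)_\bR\times_{(M_s)_\bR,\,h\sigma}M^\circ
\end{equation}
over $M^\circ\times\cT_\bR$. Consider the $S_\bR$-morphism $\Phi\colon M^\circ\to(M_s)_\bR\times S_\bR$ with first component $h\sigma$. It is the identity on the fiber over $s$. At a point of that fiber, the induced homomorphism of analytic local rings is therefore surjective. It is also injective, by Nakayama's lemma and the flatness of $M_\bR$ over $S_\bR$.

So $\Phi$ is a local isomorphism along the compact set $M_s$, and is injective on it. Hence it identifies a neighborhood of $M_s$ with a neighborhood of $M_s\times\{s\}$. Both $M$ and $M_s\times S$ are proper over $S$, so $\Phi$ restricts to an isomorphism $M_\bR|_D\cong(M_s)_\bR\times D$ for $D$ small. Over this $D$, the isomorphism \eqref{eq:pull} is the required $\Psi$.

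Its restriction to $\pi^{-1}(m)$ is the fiber at $\sigma(m)$ of the algebraic isomorphism in (i). This proves (a). The first part of (b) holds by construction. If $\cX=X/G$, then $X\to S$ is equisingular, and it is the base change of $\cX\to S\times BG$ along the smooth cover $S\to S\times BG$. So we may take $\cT=BG$, which gives the second part.

For (c), let $M\subset\mathbb P^N_S$, with homogeneous coordinates $z_i$. In the proof of the Claim we can then replace both $\Spec A$ and $B_1$ by Jouanolou's affine scheme
\[
\Bigl\{(m,w)\in M\times\mathbb P^N\ :\ \textstyle\sum_i z_i(m)w_i\neq0\Bigr\},
\]
which is flat over $M$ and has the semialgebraic section $w=\overline{z(m)}$. A continuous lift of this section through an \'etale morphism, over a semialgebraic open set, is semialgebraic. All the other maps in the construction are algebraic, so (c) follows.

\smallskip
Conversely, suppose that $\Psi$ exists. We may assume that it is the identity over $s$. Let $X\to\cX$ be a smooth morphism from an affine scheme, and let $x\in X_s(\bC)$. Near $x$, the morphism $X_\bR\to S_\bR$ is flat. Moreover, the projection $X_\bR\to(\cX_s)_\bR$ given by $\Psi$ lifts through the submersion $(X_s)_\bR\to(\cX_s)_\bR$ to a local retraction $X_\bR\to(X_s)_\bR$.

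After complexification, the germ of $X\times\overline X$ at $(x,x)$ is flat over $S\times\overline S$ and retracts onto $X_s\times\overline{X_s}$. It follows that $X\to S$ is flat at $x$, and that
\[
X\times\{x\}\longrightarrow X_s\times\overline{X_s}\longrightarrow X_s
\]
is a holomorphic retraction of germs. The argument used for $\Phi$ shows that $(X,x)\cong(X_s,x)\times(S,s)$ over $S$. So \eqref{eq:formal} holds, and $\cX\to S$ is equisingular.
\end{proof}

\section{Applications}\label{sec:app}

We exhibit pairs of complex stacks $\cX_1,\cX_2$, with good moduli spaces $M_1,M_2$, that are related as follows.

\begin{property}\label{prop:iso}
There is an isomorphism $(\cX_1)_\bR\cong(\cX_2)_\bR$ which covers an isomorphism $(M_1)_\bR\cong(M_2)_\bR$ and is complex algebraic on each fiber of $\cX_1\to M_1$.
\end{property}

By Theorem \ref{thm:ehresmann}, this holds for any two fibers of an equisingular family with affine diagonal and proper good moduli space over a connected base. We fix a connected reductive group $G$.

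\subsection{Stacks of bundles on curves and of sheaves on surfaces}

\begin{thm}
Property \ref{prop:iso} holds for the following pairs.
\begin{enumerate}[(a)]
\item The stacks of semistable $G$-bundles of a given degree $d\in\pi_1(G)$ on two smooth connected projective curves of the same genus.
\item The stacks of Gieseker semistable torsion-free sheaves with a given Hilbert polynomial on two members of a connected family of smooth polarized surfaces $(Y,L)$ with $L\cdot\omega_Y<0$.
\end{enumerate}
\end{thm}

\begin{proof}
In both cases the relative moduli stack is smooth over the base, has affine relative diagonal, and has a locally projective good moduli space \cite[\S\S4.1--4.2]{dCFI}. So Theorem \ref{thm:ehresmann} applies. In (a) we use an atlas of the connected stack of curves of the given genus, and pass from one curve to the other through a chain of its connected components.
\end{proof}

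\subsection{Dolbeault, de Rham and Betti stacks}

Let $Y$ be a smooth connected projective variety with a base point. Following \cite{Sim94,Sim97}, let $\lambda\colon R_\Hod\to\bA^1$ be the scheme of semistable principal $G$-bundles with integrable $\lambda$-connection and vanishing rational Chern classes, framed at the base point. Its fibers over $0$ and $1$ are $R_\Dol$ and $R_\dR$. We write $\cM_\Hod$, $\cM_\Dol$ and $\cM_\dR$ for the quotient stacks by $G$. The first of these has a quasi-projective good moduli space $M_\Hod$. Scaling the $\lambda$-connection defines an action of $\Gm$, which commutes with $G$ and covers the standard action on $\bA^1$.

\begin{thm}\label{thm:naht}
There is a disc $D\subset\bC$ around $0$ and a $G$-equivariant real analytic $D$-isomorphism $R_\Hod|_D\cong R_\Dol\times D$. The stacks $\cM_\Dol$ and $\cM_\dR$ satisfy Property \ref{prop:iso}, and there are $G$-equivariant real analytic isomorphisms
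\[
R_\Dol\cong R_\dR\cong\Hom(\pi_1(Y),G).
\]
\end{thm}

The local input is Simpson's isosingularity principle (\cite[\S10]{Sim94}, \cite[\S9]{Sim97}). We recall the argument in the form that we need.

\begin{lemma}\label{lem:iso}
The morphism $R_\Hod\to\bA^1$ is equisingular.
\end{lemma}

\begin{proof}
Over $\lambda\neq0$, the action of $\Gm$ makes it a product. The equisingular locus is open and $G$-stable, so it is enough to treat a point $x$ of a closed orbit in $R_\Dol$. Such a point comes from a harmonic bundle $P$ \cite[\S9]{Sim94}. The graded Lie algebra $L$ of smooth forms with values in $\operatorname{ad}P$ carries two anticommuting differentials $D''=\bar\partial+\theta$ and $D'=\partial+\bar\theta$.

Let $\widetilde L=L\oplus\bC e$ be the differential graded Lie algebra with differential $D''$ in which
\[
\deg e=1,\qquad D''e=0,\qquad [e,e]=0,\qquad [e,a]=D'a\quad(a\in L).
\]
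Over an Artinian local ring, $\lambda e+\eta$ satisfies the Maurer--Cartan equation if and only if $D''+\lambda D'+\eta$ has square zero. This says that its $(0,1)$-part is a holomorphic structure and its $(1,0)$-part is an integrable holomorphic $\lambda$-connection. So $\widetilde L$ governs the deformations of $x$ in $\cM_\Hod$, and the coefficient of $e$ is the map to $\bA^1$.

By \cite[Lemma~2.2]{Sim92}, the inclusion $(\ker D',D'')\subset(L,D'')$ is a quasi-isomorphism. Hence so is the inclusion of $\ker D'\oplus\bC e$ in $\widetilde L$, and this subalgebra is a direct product. By \cite[Thm.~2.4]{GM}, the deformation groupoid of $x$ in $\cM_\Hod$ is the product of its deformation groupoid in $\cM_\Dol$ with the formal $\lambda$-line. The ring $\widehat\cO_{R_\Hod,x}$ is a power series ring over a miniversal deformation ring of this groupoid. So \eqref{eq:formal} holds.
\end{proof}

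\begin{proof}[Proof of Theorem \ref{thm:naht}]
Since $M_\Hod$ is not proper over $\bA^1$, we compactify it by means of \cite[Thm.~11.2]{Sim97}, which says the following. Let $\Gm$ act on a quasi-projective $S$-scheme $Z$, with a linearized relatively ample line bundle. Suppose that the fixed locus is proper over $S$ and that $\lim_{\tau\to0}\tau\cdot z$ exists for all $z$. Then the set $Z^*$ of points with no limit as $\tau\to\infty$ is open, and it has a geometric quotient that is proper over $S$. Simpson verifies the three hypotheses for $M_\Hod$ over $\Spec\bC$ in \cite[\S\S10--11]{Sim97}.

Take $S=\bA^1$, with coordinate $t$, and put
\[
Z=\{(m,t,v)\in M_\Hod\times\bA^2:\lambda(m)=tv\},\qquad
\tau\cdot(m,t,v)=(\tau m,t,\tau v).
\]
The linearization and the limits are inherited from $M_\Hod$, and the fixed locus is $M_\Hod^{\Gm}\times S$. So the geometric quotient $Q$ of $Z^*$ is proper over $S$. It is a good quotient, because $Z^*$ is covered by invariant affine opens. Note that $Z^*$ contains the locus $v\neq0$.

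Let $R^*=R_\Hod\times_{M_\Hod}Z^*$. The stack $\cX=R^*/(G\times\Gm)$ has affine diagonal and good moduli space $Q$. The functions $t$ and $v$ define a morphism
\[
\cX\longrightarrow S\times\cT,\qquad \cT=BG\times(\bA^1/\Gm).
\]
Its base change to the atlas $\bA^2$ of $S\times\cT$ is $R^*\to\bA^2$. This is an open part of a base change of $R_\Hod\to\bA^1$, so it is equisingular by Lemma \ref{lem:iso}. By Theorem \ref{thm:ehresmann}, $\cX$ has a real analytic trivialization over a disc $D$ around $0$ that commutes with the morphism to $\cT$.

The preimage of the open substack $BG=\{v\neq0\}$ of $\cT$ is $\cM_\Hod$, with $t=\lambda$, and it is saturated in $\cX$. Restricting to it, we get a trivialization of $\cM_\Hod$ over $D$ that is compatible with the morphism to $BG$ and satisfies Theorem \ref{thm:ehresmann}(a). This is a $G$-equivariant trivialization of $R_\Hod$ over $D$.

For $t\in D\smallsetminus\{0\}$, scaling identifies the fiber over $t$ with $R_\dR$, algebraically and equivariantly. This gives Property \ref{prop:iso} and the first isomorphism. The second is the Riemann--Hilbert correspondence, which is a $G$-equivariant isomorphism of complex spaces \cite[\S9]{Sim94}.
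\end{proof}

\end{document}
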